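# Local universality and delocalization for a class of random nonlinear eigenvalue problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $n\times n$ matrices $F(z)$ whose entries are independent, centered random holomorphic functions with a common variance. Examples are pencils $A-zB$ and matrix polynomials with independent coefficients. Assuming $2+\varepsilon$ moments, we show that on the scale $n^{-1/2}$ the zeros of $\det F$ converge to the Ginibre point process, or to its real counterpart at real points of a real model. No moment matching and no density are required. Outside exactly solvable Gaussian models, earlier local results concerned pencils with four matching moments. We also prove that the eigenvectors are completely delocalized.

## 1. Introduction

A nonlinear eigenvalue problem is specified by an $n\times n$ matrix $F(z)$ that depends holomorphically on $z$. Its eigenvalues are the zeros of $\det F$, and its eigenvectors are the corresponding null vectors. The simplest case after the ordinary problem $X-z$ is the pencil $A-zB$. Matrix polynomials describe damped vibrations, and functions such as $A+zB+e^{-z}C$ arise from delay equations. In the basic random model, all coefficient matrices have independent centered entries.

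A few Gaussian models are exactly solvable. Krishnapur [11] proved that the eigenvalues of the complex Gaussian pencil, and those of the Gaussian power series $\sum_l G_lz^l$, are determinantal. Edelman, Kostlan and Shub [8] counted the real eigenvalues of the real Gaussian pencil, and Forrester and Mays [9] computed all its correlation functions. We know of no such formula for general Gaussian matrix polynomials.

The global distribution of the eigenvalues is universal. This was shown by Bordenave [3] for pencils and by Barbarino and Noferini [2] for matrix polynomials. One expects the local statistics to be universal as well. The closest result is due to Chafaï, García-Zelada and Xu [5]. They obtained the Ginibre limit, and with it the law of the spectral radius of $AB^{-1}$, for entries that match a complex Gaussian to fourth order and satisfy further regularity assumptions. For the ordinary problem $X-z$, the four moment condition of Tao and Vu [20] was removed in [12, 6, 15] by means of resolvent estimates and an analysis of Gaussian divisible ensembles. To our knowledge, the corresponding problem has remained open for pencils and matrix polynomials.

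In this paper we solve it for general holomorphic entries with $2+\varepsilon$ moments. Instead of the resolvent, we study how the common kernel of the first $m$ rows of $F(z)$ moves with $z$. The curvature of this family of subspaces satisfies an exact recursion in $m$, which can be analyzed by martingale methods.

### 1.1. Matrix model

Let $\mathcal D\subset\mathbb C$ be a domain, and let
$$F(z)=(f_{ij}(z))_{i,j=1}^n,\qquad z\in\mathcal D,$$
where the $f_{ij}$ are independent random holomorphic functions. Their laws may depend on $i,j,n$. We assume that
$$\mathbb Ef_{ij}(z)=0,\qquad \mathbb E|f_{ij}(z)|^2=k(z)>0,\tag{1.1}$$
with $k$ independent of $i,j,n$. Put
$$\sigma(z)^2:=\partial\bar\partial\log k(z).$$
If $\sigma(z_0)>0$, we define the rescaled eigenvalue process, with multiplicities, by
$$\mathcal X_n(z_0):=\sum_{\det F(\lambda)=0}\delta_{\sigma(z_0)\sqrt n(\lambda-z_0)}.$$
We let it be empty if $\det F\equiv0$. The probability of this event will be seen to tend to zero.

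### 1.2. Assumptions and main results

**Assumption 1.1 (On the entries).** Besides (1.1), there is $q\in(2,4]$ such that $\mathbb E|f_{ij}(z)|^q$ is bounded, uniformly in $i,j,n$ and locally uniformly in $z$.

**Assumption 1.2 (On the point).** We have $\sigma(z_0)>0$, and one of the following holds.

- ($\beta=1$) The point $z_0$ is real and all $f_{ij}$ are real on $\mathcal D\cap\mathbb R$.
- ($\beta=2$) We have $\sup_{i,j,n}|\mathbb Ef_{ij}(z_0)^2|<k(z_0)$.

**Example 1.3.** Let $F(z)=\sum_{l=0}^La_lC_lz^l$ with $L\ge1$ and $a_l>0$. Suppose that the entries of all $C_l$ are independent copies of a centered variable $\zeta$ with unit variance and $\mathbb E|\zeta|^q<\infty$. Then $\sigma>0$ everywhere. If $\zeta$ is real, for instance a random sign, then $\beta=1$ on the real axis and $\beta=2$ off it. If $|\mathbb E\zeta^2|<1$, then $\beta=2$ everywhere. The point at infinity is covered by passing to $z^LF(1/z)$.

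To describe the limits, let $G,G'$ be independent $s\times s$ standard Gaussian matrices, real for $\beta=1$ and complex for $\beta=2$. Set
$$\Phi_s(w):=\det\big(1+s^{-1/2}wG'G^{-1}\big).\tag{1.2}$$
The zeros of $\Phi_s$ are the rescaled eigenvalues of the Gaussian pencil.

**Theorem 1.4 (Local universality).** *Suppose that Assumption 1.1 holds.*

*(i) If $z_0$ satisfies Assumption 1.2, then $\mathcal X_n(z_0)$ converges in distribution, in the vague topology, to a point process $\mathrm{Gin}_\beta$ that depends only on $\beta$. This process is the limit of the zero set of $\Phi_s$ as $s\to\infty$. In particular, $\mathrm{Gin}_2$ is the determinantal process with kernel*
$$\pi^{-1}\exp\big(w\bar w'-|w|^2/2-|w'|^2/2\big).$$

*(ii) Suppose that $z_1,\dots,z_r$ satisfy Assumption 1.2 and that, for $a\ne b$,*
$$\sup_{i,j,n}\ |\mathbb Ef_{ij}(z_a)\overline{f_{ij}(z_b)}|\vee|\mathbb Ef_{ij}(z_a)f_{ij}(z_b)|<\sqrt{k(z_a)k(z_b)}.$$
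*Then the processes $\mathcal X_n(z_a)$ converge jointly, and their limits are independent.*

**Remark 1.5.** The scaled correlation functions of the real Gaussian pencil were identified in [9] with those of the real Ginibre ensemble. This explains the notation $\mathrm{Gin}_1$, but is not used in the proof.

The following consequence removes the moment matching and regularity assumptions of [5].

**Corollary 1.6.** *Let $A,B$ be independent matrices with independent centered entries of unit variance and bounded $q$-th moments. If $\sup_{i,j,n}|\mathbb Eb_{ij}^2|<1$, then $B$ is invertible with probability tending to one, and for $t>0$ the spectral radius satisfies*
$$\mathbb P\big(\operatorname{spr}(AB^{-1})\le t\sqrt n\big)\longrightarrow\prod_{l\ge1}\Big(e^{-1/t^2}\sum_{j=0}^{l-1}\frac{t^{-2j}}{j!}\Big).$$
*If instead $A,B$ are real, then $n^{-1/2}\operatorname{spr}(AB^{-1})$ converges in distribution to $1/\operatorname{dist}(0,\mathrm{Gin}_1)$.*

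**Theorem 1.7 (Complete delocalization).** *Suppose that Assumption 1.1 holds. Let $\mathcal K\subset\mathcal D$ be compact and let $\delta,\alpha>0$. For large $n$, with probability at least $1-n^{-\alpha}$, every unit vector $u$ with $F(z)u=0$ for some $z\in\mathcal K$ satisfies*
$$\|u\|_\infty\le n^{-1/2+\delta}.$$

In Example 1.3 this covers all eigenvectors, since the theorem applies to both $F(z)$ and $z^LF(1/z)$ on the closed unit disc.

### 1.3. Outline of the proof strategy and novelties

Fix $\rho\ge1$ and use the local coordinate
$$z(w):=z_0+\frac{w}{\sigma(z_0)\sqrt n}.$$
Let $K(w)\subset\mathbb C^n$ be the common kernel of the first $n-s$ rows of $F(z(w))$. We let $n\to\infty$ first and $s\to\infty$ afterwards.

**Definition 1.8.** The family $K$ is *$\varepsilon$-flat* if $\dim K(0)=s$ and, for $|w|\le2\rho$, the space $K(w)$ is the graph of a map
$$Z(w)=\sum_{l\ge1}Z_lw^l:\ K(0)\to K(0)^\perp$$
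such that
$$\big|\|Z_1\|_{\rm HS}-1\big|\le\varepsilon,\qquad\|Z_1\|\le\varepsilon,\qquad\sum_{l\ge2}(2\rho)^l\|Z_l\|_{\rm HS}\le\varepsilon.\tag{1.3}$$

Thus a flat family moves almost linearly, with unit total speed, and the motion is shared among many directions. The first and main step is the following.

**Theorem 1.9.** *Suppose that Assumption 1.1 holds and $\sigma(z_0)>0$. For every $\varepsilon>0$,*
$$\lim_{s\to\infty}\limsup_{n\to\infty}\mathbb P(K\text{ is not }\varepsilon\text{-flat})=0.$$

The second step is a comparison. The eigenvalues are determined by the restriction of the last $s$ rows to $K(w)$, and the central limit theorem allows us to make these rows Gaussian. In the last step we couple the resulting $s\times s$ determinant with $\Phi_s$.

The replacement of a few rows by Gaussian ones comes from the work of Tao and Vu [18] on the least singular value. Exposing the rows one at a time is Girko's method of perpendiculars, see [13]. Both arguments concern a single matrix. Following a family of matrices requires two further ingredients.

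- (Curvature.) The trace of the curvature of the kernel is, up to a summable error, a martingale plus a deterministic drift. The drift depends only on the covariance of the entries, which is why no moment matching is needed.
- (Rigidity.) Averaged information on two traces of the curvature forces the holomorphic family to be flat. This deterministic statement is independent of the dimensions, and it spares us any estimate of higher derivatives.

### 1.4. Notation and organization

We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm, and $\mathbf e_j$ for the standard basis vectors. Rows of a matrix are row vectors. We set
$$\gamma:=q/2\in(1,2],\qquad\theta:=1-1/\gamma.$$
The positive constants $C,c$ may depend on the model and on $\rho$, but not on $n,m,s$. By Cauchy's formula, the suprema of $f_{ij}$ and $f_{ij}'$ on compact sets have bounded $q$-th moments.

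We call an $n\times n$ matrix $X$ *admissible* if its entries are independent and centered, with unit variance and $q$-th moments at most $C$. An example is
$$X(w):=F(z(w))/\sqrt{k(z(w))}.$$
For an admissible matrix with rows $x_1,\dots,x_n$, let $\Pi_m$ be the orthogonal projection onto the common kernel of $x_1,\dots,x_m$. Put
$$d_m:=\|x_{m+1}\Pi_m\|^2,\qquad\mathcal E_m:=\{d_l\ge(n-l)/32\text{ for all }l<m\}.$$
On $\mathcal E_m$ the rank of $\Pi_m$ is $n-m$. If $d_m>0$, then
$$\Pi_{m+1}=\Pi_m-ee^*,\qquad e:=\Pi_mx_{m+1}^*/\sqrt{d_m}.\tag{1.4}$$
Conditional expectation given the first $m$ rows is denoted by $\mathbb E_m$.

In Section 2 we deduce the main results from Theorem 1.9 and two lemmas. Section 3 contains the estimates for a single row and proves the first lemma. Sections 4 and 5 prove Theorem 1.9. Section 6 proves the second lemma, which concerns Gaussian rows. Section 7 contains comments.

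## 2. Proofs of Theorem 1.4 and Theorem 1.7

Let $p_*:=\lceil(\log n)^2\rceil$ and $m_*:=n-p_*$.

**Lemma 2.1.** *Let $X$ be admissible and $m\ge m_*$.*

*(i) For every integer $\ell\ge1$ and $n\ge n_0(\ell)$, we have $\mathbb E(\Pi_m)_{jj}^\ell\le n^{1-\ell}$ for all $j$.*

*(ii) Let $\widetilde X$ be another admissible matrix, with projections $\widetilde\Pi_m$. Suppose that the pairs $(x_{ij},\tilde x_{ij})$ are independent and that $|\mathbb E\tilde x_{ij}\bar x_{ij}|\le\varrho$ for a constant $\varrho<1$. Then, for large $n$ and every deterministic $D$ with $\|D\|\le1$,*
$$\mathbb E\|\widetilde\Pi_mD\Pi_m\|_{\rm HS}^2\le n^{-c},\qquad c=c(\varrho)>0.$$

Let $\mathcal A$ be the Banach space of functions continuous on $|w|\le\rho$ and holomorphic inside. Fix a continuous $\varphi\ge0$ with compact support in $|w|<\rho$, and define
$$\Lambda(\Psi):=\exp\Big(-\sum_{\Psi(w)=0}\varphi(w)\Big),\qquad\Lambda(0):=1.$$
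By Hurwitz's theorem, $\Lambda$ is continuous at every nonzero $\Psi\in\mathcal A$.

For a flat family, let the columns of $N_0$ be an orthonormal basis of $K(0)$. The $n\times s$ matrix
$$N(w):=(1+Z(w))N_0=\sum_{l\ge0}N_lw^l$$
is a holomorphic frame of $K(w)$. If $\beta=1$, we choose $N_0$ real, and then all $N_l$ are real. Let $\Gamma$ be an $s\times n$ standard Gaussian matrix of type $\beta$.

**Lemma 2.2.** *The family $(\Phi_s)$ is tight in $\mathcal A$. For every $\eta>0$ there is $\varepsilon\in(0,1]$ such that*
$$|\mathbb E\Lambda(\det\Gamma N)-\mathbb E\Lambda(\Phi_s)|\le\eta$$
*for all $s$, all $n\ge2s$ and every deterministic $\varepsilon$-flat family, with real $N_l$ if $\beta=1$.*

### 2.1. Comparison with Gaussian rows

Fix $s$ and $\varepsilon\le1$, and let $\mathcal F$ be the event that $K$ is $\varepsilon$-flat. Write $P(w)$ for the first $n-s$ rows and $Q(w)$ for the last $s$ rows of $F(z(w))/\sqrt{k(z_0)}$.

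On $\mathcal F$, let $L_0$ be an orthonormal frame of $K(0)^\perp$. Then
$$\binom{P}{Q}\,(L_0\ \ N)=\begin{pmatrix}PL_0&0\\QL_0&QN\end{pmatrix}.$$
Both $(L_0\ \ N(w))$ and $P(w)L_0$ are invertible, because $K(w)$ is a graph over $K(0)$. Hence
$$\det F(z(w))\text{ and }\det Q(w)N(w)\text{ have the same zeros in }|w|<2\rho,\tag{2.1}$$
including multiplicities.

**Lemma 2.3.** *As $n\to\infty$, in probability,*
$$\mathbf 1_{\mathcal F}\big|\mathbb E_{n-s}\Lambda(\det QN)-\mathbb E_\Gamma\Lambda(\det\Gamma N)\big|\to0.$$
*Moreover, $\mathbb P(\mathcal F,\ \det Q(0)N_0=0)\to0$.*

*Proof.* On $\mathcal F$ we have
$$\sum_l(2\rho)^l\|N_l\|_{\rm HS}\le C_s.\tag{2.2}$$
Write $\Pi(w)=\Pi_{n-s}(w)$, so that $N(w)=\Pi(w)N(w)$. Cauchy's formula on $|w|=1$, Jensen's inequality and Lemma 2.1(i) give
$$\mathbb E\,\mathbf 1_{\mathcal F}\sum_j\|\mathbf e_j^*N_l\|^6\le C_s\sup_{|w|=1}\sum_j\mathbb E\,\Pi(w)_{jj}^3\le C_s/n.\tag{2.3}$$

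If $\beta=2$, put $D_i=\operatorname{diag}(\mathbb Ex_{ij}(0)^2)_j$ for $i>n-s$. Since $\|x_{ij}(w)-x_{ij}(0)\|_{L^2}\le Cn^{-1/2}$, Lemma 2.1(ii) applies to $X(w)$ and $\overline{X(w')}$. We have
$$N(w')^TD_iN(w)=N(w')^T\,\overline{\Pi(w')}D_i\Pi(w)\,N(w).$$
Cauchy's formula therefore yields
$$\mathbb E\,\mathbf 1_{\mathcal F}\|N_l^TD_iN_{l'}\|^2\to0\qquad(\beta=2).\tag{2.4}$$

By passing to almost surely convergent subsequences, it suffices to consider a deterministic sequence of frames for which (2.2) holds and the quantities in (2.3) and (2.4) tend to zero. We may also assume that each $N_l^*N_{l'}$ converges.

For $|w|\le2\rho$ we have $\mathbb E\|(Q(w)-Q(0))N(w)\|_{\rm HS}^2\le C_s/n$. By Cauchy's formula we may thus replace $Q(w)$ with $Q(0)$ on $|w|\le\rho$. On this disc the terms with $l>l_0$ contribute at most $C_s2^{-l_0}$ to the expected supremum norm of $Q(0)N$ or $\Gamma N$.

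The rows of the finite array $(Q(0)N_l)_{l\le l_0}$ are independent. Each is a sum of independent vectors, and these satisfy Lyapunov's condition by (2.2) and (2.3). The covariances are $N_l^*N_{l'}$, as they are for $\Gamma$. For $\beta=1$ everything is real, while for $\beta=2$ the pseudo-covariances tend to zero by (2.4).

Consequently $QN$ and $\Gamma N$ converge in distribution in $\mathcal A^{s\times s}$ to the same limit. Its value at $w=0$ is a standard Gaussian matrix, which is almost surely invertible. Both assertions follow. ∎

### 2.2. Proof of Theorem 1.4 and Corollary 1.6

Put $a_n=\mathbb E\Lambda(\det F(z(\cdot)))$ and $b_s=\mathbb E\Lambda(\Phi_s)$. Given $\eta$, choose $\varepsilon$ by Lemma 2.2. By (2.1) and Lemma 2.3,
$$\limsup_n|a_n-b_s|\le\eta+\limsup_n\mathbb P(\mathcal F^c).$$
Theorem 1.9 now gives
$$\lim_{s\to\infty}\limsup_{n\to\infty}|a_n-b_s|=0.$$
Hence $(b_s)$ is a Cauchy sequence, and $a_n$ converges to its limit. In the same way, $\mathbb P(\det F(z_0)=0)\to0$.

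The zero processes of $\Phi_s$ are tight, because $(\Phi_s)$ is tight for every $\rho$ and $\Phi_s(0)=1$. Their Laplace functionals converge, so they converge to a process $\mathrm{Gin}_\beta$. Since $\varphi$ and $\rho$ are arbitrary, $\mathcal X_n(z_0)$ has the same limit.

For $\beta=2$, it is proved in [11] that the zeros of $\Phi_s$ are determinantal, with kernel
$$\frac{(1+w\bar w'/s)^{s-1}}{\pi(1+|w|^2/s)^{(s+1)/2}(1+|w'|^2/s)^{(s+1)/2}}.$$
This converges locally uniformly to the Ginibre kernel, which proves (i).

For (ii), construct a frame $N^a$ at each point $z_a$, and apply the central limit theorem in Lemma 2.3 jointly. For $a\ne b$, the cross-covariances have the forms $(N_l^a)^*DN_{l'}^b$ and $(N_l^a)^TDN_{l'}^b$, with deterministic diagonal matrices $D$ of norm at most one. They tend to zero by the argument for (2.4). Here Lemma 2.1(ii) is applied to $X^b(w')$ together with $X^a(w)$ or $\overline{X^a(w)}$. The last rows can therefore be replaced by independent Gaussian matrices at the different points. Lemma 2.2, applied to each factor, completes the proof of (ii).

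For the corollary take $F(z)=B-zA$ and $z_0=0$, so that $\sigma(0)=1$. When $B$ is invertible,
$$n^{-1/2}\operatorname{spr}(AB^{-1})=1/\operatorname{dist}(0,\mathcal X_n(0)).$$
The explicit formula follows from Kostlan's theorem: the squared moduli of $\mathrm{Gin}_2$ are distributed as a set of independent $\mathrm{Gamma}(l,1)$ variables, $l\ge1$, see [10]. ∎

### 2.3. Proof of Theorem 1.7

As in [16], we reduce the claim to approximate null vectors at deterministic points. For null vectors of a single matrix with subgaussian entries, see also [14].

Take a net in $\mathcal K$ of mesh $n^{-\alpha-4}$ and polynomial size. At a net point $z$, let $P$ consist of the first $m_*$ rows of $F(z)/\sqrt{k(z)}$, and let $\Pi$ project onto $\ker P$. Outside an event of probability smaller than any power of $n$, the following hold at all net points.

First, $\max_j\Pi_{jj}\le n^{-1+\delta}$, by Lemma 2.1(i) and Markov's inequality. Second, each row of $P$ has distance at least one from the span of the others, by Lemma 3.1(c) below. The sum of the inverse squares of these distances equals $\operatorname{Tr}(PP^*)^{-1}$, so this trace is at most $n$.

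By Markov's inequality, $\|F'\|\le n^{\alpha+2}$ on a fixed neighborhood of $\mathcal K$, outside an event of probability $Cn^{-2\alpha-2}$. If $F(z')u=0$ with $\|u\|=1$, then $\|Pu\|\le Cn^{-2}$ at the net point nearest to $z'$. Hence
$$|u_j|\le\Pi_{jj}^{1/2}+\|u-\Pi u\|\le n^{-1/2+\delta/2}+Cn^{-3/2}.\qquad∎$$

## 3. Adding one row

### 3.1. Linear and quadratic forms

**Lemma 3.1.** *Let $x,\tilde x$ be row vectors such that the pairs $(x_j,\tilde x_j)$ are independent and centered, with $q$-th moments at most $C$. Let $T$ be deterministic.*

*(a) $\mathbb E\|xT\|^q\le C\|T\|_{\rm HS}^q$.*

*(b) If $\operatorname{rank}T\le p$, then $\|\tilde xTx^*-\mathbb E\tilde xTx^*\|_{L^\gamma}\le Cp^{1/2-\theta}\|T\|_{\rm HS}$.*

*(c) If the $x_j$ have unit variance and $\Pi$ is an orthogonal projection of rank $p$, then $\mathbb P(\|x\Pi\|^2<p/8)\le Ce^{-cp}$.*

*Proof.* The Marcinkiewicz–Zygmund inequality gives $\mathbb E|xu|^q\le C\|u\|^q$ for every vector $u$. Summing over the columns of $T$ by Minkowski's inequality in $L^\gamma$ gives (a).

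For (b) we use the inequality of von Bahr and Esseen [1]. For real martingale differences $\Delta_l$ and $1\le\gamma\le2$, it states that
$$\mathbb E\Big|\sum_l\Delta_l\Big|^\gamma\le2\sum_l\mathbb E|\Delta_l|^\gamma.\tag{3.1}$$
It bounds the centered diagonal part of the form in $L^\gamma$ by $C(\sum_j|T_{jj}|^\gamma)^{1/\gamma}$. This is at most $C$ times the Schatten $\gamma$-norm of $T$, which is at most $p^{1/\gamma-1/2}\|T\|_{\rm HS}$. The off-diagonal part has $L^2$ norm at most $C\|T\|_{\rm HS}$.

For (c) we use the truncation argument of [19]. Choose a constant $M$ such that, for each $j$, the event $|x_j|\le M$ has probability at least $3/4$ and the conditional variance of $x_j$ on it is at least $1/2$. Let $J=\{j:|x_j|\le M\}$. Since $\sum_j\Pi_{jj}^2\le p$, Hoeffding's inequality gives $\sum_{j\in J}\Pi_{jj}\ge p/2$ outside an event of probability $e^{-p/8}$.

Condition on such a set $J$ and on the entries outside it. The conditional mean of $\|x\Pi\|^2$ is at least $p/4$. By Talagrand's inequality [17], a convex $1$-Lipschitz function of independent variables bounded by $M$ deviates from its median by more than $t$ with probability at most $Ce^{-ct^2/M^2}$. Thus the median of $\|x\Pi\|$ is at least $\sqrt p/2-C$, and (c) follows. ∎

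In the setting of (c), write $d=\|x\Pi\|^2$. By (b),
$$\|d/p-1\|_{L^\gamma}\le Cp^{-\theta}.\tag{3.2}$$
Define
$$\chi:=\mathbf 1(d\ge p/32),\qquad\xi:=\chi\,p/d\in[0,32].$$
Then $|\xi-1|\le C(1\wedge|d/p-1|)$. The exponent conjugate to $\gamma$ is $1/\theta$, so Hölder's inequality gives, for any random variable $W$,
$$|\mathbb E\xi W-\mathbb EW|\le Cp^{-\theta^2}\|W\|_{L^\gamma}.\tag{3.3}$$

### 3.2. Proof of Lemma 2.1

Both random quantities in the lemma are nonincreasing in $m$, so it suffices to bound them at $m_*$. By Lemma 3.1(c), $\mathbb P(\mathcal E_{m_*}^c)\le Ce^{-cp_*}$, which is smaller than any power of $n$. Consider a step $m<m_*$ on $\mathcal E_m$, and write $p=n-m$, $x=x_{m+1}$, $d=d_m$.

(i) Suppose that $(\Pi_m)_{jj}>0$, and put $u=\Pi_m\mathbf e_j/\|\Pi_m\mathbf e_j\|$. By (1.4), on $\mathcal E_{m+1}$,
$$(\Pi_{m+1})_{jj}=(\Pi_m)_{jj}\big(1-|xu|^2/d\big)\le(\Pi_m)_{jj}\,e^{-W/p},$$
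where
$$W:=(1+\eta)^{-1}(|xu|^2\wedge M)\,\mathbf 1\big(d\le(1+\eta)p\big).$$
By Lemma 3.1(a) and (3.2), we can choose $\eta$ small and $M$ large so that $\mathbb E_mW\ge1-1/(4\ell)$ for all large $p$. As $W\le M$, it follows that $\mathbb E_me^{-\ell W/p}\le1-(\ell-\frac12)/p$ for large $p$. Iterating,
$$\mathbb E\big[(\Pi_{m_*})_{jj}^\ell;\mathcal E_{m_*}\big]\le\big((p_*+1)/n\big)^{\ell-1/2},$$
which proves (i).

(ii) Work on $\mathcal E_m\cap\widetilde{\mathcal E}_m$. Put $T=\widetilde\Pi_mD\Pi_m$ and $Y_m=\|T\|_{\rm HS}^2$. If $d,\tilde d>0$, then (1.4) gives
$$Y_m-Y_{m+1}=\frac{\|Tx^*\|^2}{d}+\frac{\|\tilde xT\|^2}{\tilde d}-\frac{|\tilde xTx^*|^2}{d\tilde d}.$$
We have $|\mathbb E_m\tilde xTx^*|\le\varrho\sum_j|T_{jj}|\le\varrho\sqrt{pY_m}$. Fix a small $\eta>0$. By Lemma 3.1(b), the event
$$|d/p-1|\le\eta,\qquad|\tilde d/p-1|\le\eta,\qquad|\tilde xTx^*|\le(\varrho+\eta)\sqrt{pY_m}$$
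has conditional probability $1-O(p^{-c})$. By Lemma 3.1(a) and Hölder's inequality, the expectations of $\|Tx^*\|^2$ and $\|\tilde xT\|^2$ on this event are at least $(1-O(p^{-c}))Y_m$. Off the event we use $Y_{m+1}\le Y_m$. Thus, for $\eta$ small and $p$ large,
$$\mathbb E_m(Y_m-Y_{m+1})\ge\Big(\frac{2-O(p^{-c})}{1+\eta}-\frac{(\varrho+\eta)^2}{(1-\eta)^2}\Big)\frac{Y_m}p\ge(1+c)\frac{Y_m}p.$$
Since $Y_0\le n$, iteration gives
$$\mathbb E\big[Y_{m_*};\mathcal E_{m_*}\cap\widetilde{\mathcal E}_{m_*}\big]\le n\big((p_*+1)/n\big)^{1+c}.$$
This proves (ii). ∎

## 4. Curvature of the kernel

Throughout this section, $|w|\le3\rho$ and $n$ is large.

### 4.1. An exact recursion

Consider a holomorphic family of subspaces of $\mathbb C^n$ with projections $\Pi(w)$. Define
$$S:=\partial_w\Pi,\qquad R:=S^*S.$$
We call $R$ the curvature. For a holomorphic section $u(w)$, differentiating $\Pi u=u$ gives
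$$Su=(1-\Pi)u',\qquad(\bar\partial\Pi)u=0.$$
The second identity implies $\Pi S=0$. Differentiating $\Pi^2=\Pi$ then shows that $S=(1-\Pi)S\Pi$. In particular,
$$\operatorname{Tr}S=0,\qquad R=\Pi R\Pi.$$

On $\mathcal E_m(w)$ the first $m$ rows have full rank near $w$. Hence $S_m$, $R_m$ and $t_m:=\operatorname{Tr}R_m$ are defined at $w$, with $R_0=0$.

Let $\mathbf f(w)$ be row $m+1$ of $F(z(w))$. Regarding $k$ as a function of $w$, put
$$x:=\frac{\mathbf f}{\sqrt k},\qquad y:=\frac{\partial_w\mathbf f-(\partial_w\log k)\mathbf f}{\sqrt k}.$$
The pairs $(x_j,\sqrt n\,y_j)$ are independent and centered, with bounded $q$-th moments. Differentiating (1.1) gives
$$\mathbb Ey_j\bar x_j=0,\qquad\mathbb E|y_j|^2=\frac\nu n,\qquad\nu:=\frac{\sigma(z(w))^2}{\sigma(z_0)^2}=1+O(n^{-1/2}).\tag{4.1}$$

**Lemma 4.1.** *On $\mathcal E_{m+1}(w)$,*
$$R_{m+1}=\Pi_{m+1}\Big(R_m+\frac{g^*g}{d_m}\Big)\Pi_{m+1},\qquad g:=y\Pi_m+xS_m.\tag{4.2}$$

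*Proof.* Let $u$ be a holomorphic section of the kernel of the first $m+1$ rows. Differentiating $\mathbf fu=0$ gives $yu+xu'=0$. With $e$ from (1.4),
$$xu'=x\Pi_mu'+xS_mu=\sqrt{d_m}\,e^*u'+xS_mu.$$
Hence $e^*u'=-gu/\sqrt{d_m}$, and
$$S_{m+1}u=S_mu+ee^*u'=S_mu-\frac{gu}{\sqrt{d_m}}\,e.$$
The last two terms are orthogonal. Taking squared norms gives (4.2). ∎

### 4.2. Estimates at a fixed point

**Proposition 4.2.** *There is a constant $s_0$ such that, for $p=n-m\ge s_0$,*
$$\mathbb E\big[|t_m-\nu m/n|^\gamma;\mathcal E_m(w)\big]\le Cp^{-c},\tag{4.3}$$
$$\mathbb E\big[1\wedge\operatorname{Tr}R_m^2;\mathcal E_m(w)\big]\le Cp^{-c}.\tag{4.4}$$

*Proof.* We first examine one step, conditionally on the first $m$ rows and on $\mathcal E_m(w)$. We drop the index $m$, and $L^a$ norms refer to the new row. By (4.1) and Lemma 3.1(a),
$$\mathbb E_mg^*g=\frac\nu n\Pi+R,\qquad\big\|\|g\|^2\big\|_{L^\gamma}+\|xRx^*\|_{L^\gamma}\le C(1+t).\tag{4.5}$$

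The form $gx^*=y\Pi x^*+xSx^*$ has mean zero, by (4.1) and $\operatorname{Tr}S=0$. Since $ge=gx^*/\sqrt d$, Lemma 3.1(b) gives
$$\|\chi\,ge\|_{L^\gamma}\le Cp^{-\theta}\sqrt{1+t}.$$
Also $\|\chi\,ge\|_{L^{2\gamma}}\le C\sqrt{1+t}$, because $|ge|\le\|g\|$. As $\gamma\le2<2\gamma$, interpolation yields
$$\mathbb E_m\chi|ge|^2\le C(1+t)p^{-c}.\tag{4.6}$$

*The trace.* By (4.2),
$$\Delta_m:=\chi(t_{m+1}-t_m)=\frac\xi p\big(\|g\|^2-xRx^*-|ge|^2\big).$$
The first two terms in the bracket have means $\nu p/n+t$ and $t$. Thus (3.3), (4.5) and (4.6) give
$$\Big|\mathbb E_m\Delta_m-\frac\nu n\Big|\le C(1+t)p^{-1-c},\qquad\mathbb E_m|\Delta_m|^\gamma\le C(1+t)^\gamma p^{-\gamma}.\tag{4.7}$$

Off $\mathcal E_m(w)$, define $\Delta_m=\nu/n$. Then $\hat t_m:=\sum_{l<m}\Delta_l$ equals $t_m$ on $\mathcal E_m(w)$. Let $U_m$ be the unconditional $L^\gamma$ norm of $\hat t_m-\nu m/n$. We split this variable into its martingale part and its drift, and apply (3.1) and (4.7):
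$$U_m\le C\Big(1+\max_{l<m}U_l\Big)\Big[\Big(\sum_{j>p}j^{-\gamma}\Big)^{1/\gamma}+\sum_{j>p}j^{-1-c}\Big]\le C\Big(1+\max_{l<m}U_l\Big)p^{-c}.$$
If $s_0$ is large, induction gives $U_m\le1$ for $p\ge s_0$, and (4.3) follows. In particular,
$$\mathbb E[(1+t_m)^\gamma;\mathcal E_m(w)]\le C.\tag{4.8}$$

*The trace of the square.* Suppose that $\operatorname{Tr}R^2\le1$, so that $\|R\|\le1$. On $\{\chi=1\}$ put $h=g\Pi_{m+1}=g-(ge)e^*$. By (4.2),
$$\operatorname{Tr}R_{m+1}^2=\big[\operatorname{Tr}R^2-2e^*R^2e+(e^*Re)^2\big]+\frac{2hRh^*}d+\frac{\|h\|^4}{d^2}.$$
All three summands are nonnegative, and $hRh^*\le gRg^*+3\|g\||ge|$. Using $1\wedge a^2\le a^\gamma$ for $a\ge0$, and $e^*Re\le1$, we obtain
$$\begin{aligned}\chi\,(1\wedge\operatorname{Tr}R_{m+1}^2)\le\operatorname{Tr}R^2&+\frac{2\xi}p\big(gRg^*-xR^2x^*+3\|g\||ge|\big)\\&+Cp^{-\gamma}\big((xRx^*)^\gamma+\|g\|^{2\gamma}\big).\end{aligned}$$
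By (4.5), $\mathbb E_m(gRg^*-xR^2x^*)=\nu t/n\le Ct/p$. Hence (3.3), (4.5) and (4.6) imply
$$\mathbb E_m\,\chi\,(1\wedge\operatorname{Tr}R_{m+1}^2)\le1\wedge\operatorname{Tr}R_m^2+C(1+t_m)^\gamma p^{-1-c}.$$
This inequality is trivial if $\operatorname{Tr}R_m^2>1$. Taking expectations on $\mathcal E_m(w)$, using (4.8), and summing over the steps proves (4.4). ∎

### 4.3. Uniformity in the spectral parameter

Let $\mathcal E_m^*:=\bigcap_{|w|\le3\rho}\mathcal E_m(w)$.

**Lemma 4.3.** *For $s\ge s_0$ we have $\mathbb P(\mathcal E_{n-s}^*)\ge1-Cs^{1-\gamma}$.*

*Proof.* On $\mathcal E_m^*$ the projection $\Pi_m(w)$ is smooth on the closed disc, with $\partial\Pi_m=S_m$ and $\bar\partial\Pi_m=S_m^*$. Put $\psi(w)=\|x(w)\Pi_m(w)\|$, where $x$ is row $m+1$ of $X$. The entries of $\nabla x$ are centered and have $L^q$ norm at most $Cn^{-1/2}$. Lemma 3.1(a) therefore gives
$$\mathbb E_m|\nabla\psi(w)|^q\le C(1+t_m(w))^\gamma.$$

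Since $q>2$, Morrey's inequality bounds the oscillation of $\psi$ on the disc by $C(\int|\nabla\psi|^q\,dA)^{1/q}$. If $\psi(0)^2\ge p/8$ and the oscillation is at most $\sqrt{p/32}$, then $\psi^2\ge p/32$ on the whole disc. By Lemma 3.1(c), Markov's inequality and (4.8),
$$\mathbb P(\mathcal E_m^*\setminus\mathcal E_{m+1}^*)\le Ce^{-cp}+Cp^{-\gamma}.$$
Summing over $p>s$ completes the proof. ∎

## 5. Proof of Theorem 1.9

For a holomorphic family of subspaces defined near $|w|\le3\rho$, set
$$I:=\int_{|w|\le3\rho}\big(|\operatorname{Tr}R-1|+1\wedge\operatorname{Tr}R^2\big)\,dA.$$

**Lemma 5.1.** *Let $K(w)$ be the kernel of a holomorphic $(n-s)\times n$ matrix that has full rank on $|w|\le3\rho$. For every $\varepsilon>0$ there is $\delta=\delta(\varepsilon,\rho)>0$, independent of $n$ and $s$, such that $I\le\delta$ implies that $K$ is $\varepsilon$-flat.*

*Proof.* Consider any sequence of such families, of arbitrary dimensions, with $I\to0$. We show that they are eventually $\varepsilon$-flat.

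*Step 1: the Plücker vector.* The signed maximal minors of the matrix define a nowhere vanishing holomorphic vector $\Omega(w)\in\bigwedge^s\mathbb C^n$ that represents $K(w)$. We have
$$\partial\bar\partial\log\|\Omega\|^2=\operatorname{Tr}R.\tag{5.1}$$
Indeed, near any $w_0$ the space $K(w)$ is the graph over $K(w_0)$ of a map $Z(w)=(w-w_0)S(w_0)+O(|w-w_0|^2)$. Up to the squared modulus of a zero-free holomorphic function, $\|\Omega\|^2$ equals $\det(1+Z^*Z)$, and (5.1) follows.

Multiply $\Omega$ by a zero-free holomorphic function on the open disc so that
$$u:=\log\|\Omega\|^2-|w|^2$$
has boundary values zero. Then $\partial\bar\partial u=\operatorname{Tr}R-1$, and Green's formula gives $\int|u|\,dA\le CI\to0$. The maximum principle gives $\|\Omega\|^2\le e^{9\rho^2}$.

The functions $\kappa(w,w'):=\Omega(w')^*\Omega(w)$ are uniformly bounded and holomorphic in $(w,\bar w')$. Every subsequential limit equals $e^{|w|^2}$ on the diagonal, and this determines it. Therefore
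$$\kappa(w,w')\to e^{w\bar w'}\tag{5.2}$$
locally uniformly, with all derivatives. By (5.1), $\operatorname{Tr}R\to1$ locally uniformly. In particular the projections $\Pi(w)$ are uniformly Lipschitz on compact subsets of the disc.

*Step 2: the largest angle.* We claim that $\int\|S\|\,dA\to0$. Where $\operatorname{Tr}R^2<1$, we have $\|S\|\le(\operatorname{Tr}R^2)^{1/4}$. The remaining set has area at most $I$, and on it $\|S\|\le1+|\operatorname{Tr}R-1|$. This proves the claim.

Let $a=5\rho/2$ and $|w|\le a$. Integrate $\nabla\Pi$ along the segment from $\zeta$ to $\zeta+w$, and average over $|\zeta|\le\eta$, where $\eta\le\rho/4$. With the Lipschitz bound this gives
$$\|\Pi(w)-\Pi(0)\|\le C\eta+C\eta^{-2}\int\|S\|\,dA.$$
Hence $\|\Pi(w)-\Pi(0)\|\to0$ uniformly for $|w|\le a$. This norm is the sine of the largest principal angle between $K(w)$ and $K(0)$. Thus $K(w)$ is eventually the graph of a holomorphic map $Z(w)=\sum_{l\ge1}Z_lw^l$ over $K(0)$, and
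$$\sup_{|w|\le a}\|Z(w)\|\to0.\tag{5.3}$$
By Cauchy's formula, $\|Z_1\|\to0$. Moreover $\|Z_1\|_{\rm HS}^2=\operatorname{Tr}R(0)\to1$.

*Step 3: the higher coefficients.* By (5.2), uniformly for $|w|\le a$,
$$\det\big(1+Z(w)^*Z(w)\big)=\frac{\kappa(w,w)\kappa(0,0)}{|\kappa(w,0)|^2}\to e^{|w|^2}.$$
Together with (5.3), this gives $\|Z(w)\|_{\rm HS}^2\to|w|^2$. Averaging over $|w|=a$, we find
$$\sum_{l\ge1}a^{2l}\|Z_l\|_{\rm HS}^2\to a^2.$$
The term $l=1$ already tends to $a^2$, so the sum over $l\ge2$ tends to zero. Since $2\rho<a$, the Cauchy–Schwarz inequality gives the last condition in (1.3). ∎

*Proof of Theorem 1.9.* On $\mathcal E_{n-s}^*$ the first $n-s$ rows have full rank on $|w|\le3\rho$. For fixed $s$ we have $\nu(n-s)/n\to1$ uniformly in $w$. Proposition 4.2 and Fubini's theorem give
$$\limsup_n\mathbb E[I;\mathcal E_{n-s}^*]\le Cs^{-c}.$$
By Lemma 4.3, Lemma 5.1 and Markov's inequality,
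$$\limsup_n\mathbb P(K\text{ is not }\varepsilon\text{-flat})\le Cs^{1-\gamma}+C\delta(\varepsilon,\rho)^{-1}s^{-c}.$$
The right side tends to zero as $s\to\infty$. ∎

## 6. The Gaussian determinant: proof of Lemma 2.2

We first need a continuity estimate that does not depend on the dimensions. It rests on the orthogonality of minors, which was used for characteristic polynomials in [4].

**Lemma 6.1.** *Let $Y$ be a deterministic complex $n\times s$ matrix with $\|Y\|_{\rm HS}\le M$, at Hilbert–Schmidt distance at most $1/4$ from a matrix of rank at most $J$. If $\|Y'-Y\|_{\rm HS}\le1/4$, then*
$$\|\det(1+\Gamma Y')\|_{L^2}\le C_{J,M},$$
$$\|\det(1+\Gamma Y')-\det(1+\Gamma Y)\|_{L^2}\le C_{J,M}\|Y'-Y\|_{\rm HS}.$$

*Proof.* Expand $\det(1+\Gamma Y')$ in principal minors and use the Cauchy–Binet formula. Distinct minors of $\Gamma$ are orthogonal in $L^2$, and a minor of order $l$ has squared norm $l!$. Hence
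$$\mathbb E|\det(1+\Gamma Y')|^2=\sum_l l!\,\mathsf e_l,$$
where $\mathsf e_l$ is the $l$-th elementary symmetric function of the squared singular values of $Y'$. The $J$ largest of these sum to at most $(M+1)^2$, and the others sum to at most $1/4$. Therefore
$$\sum_l l!\,\mathsf e_l\le\sum_{i=0}^J\sum_{l\ge i}\binom li(M+1)^{2i}4^{-(l-i)}=\sum_{i=0}^J(M+1)^{2i}(4/3)^{i+1}.$$
This is the first bound. The second follows from Schwarz's lemma for the $L^2$-valued holomorphic function $\zeta\mapsto\det(1+\Gamma(Y+\zeta E))$, where $\|E\|_{\rm HS}=1$ and $|\zeta|\le1/4$. ∎

*Proof of Lemma 2.2.* The matrix $G:=\Gamma N_0$ is standard Gaussian and independent of the restriction of $\Gamma$ to $K(0)^\perp$. We have
$$\frac{\det\Gamma N(w)}{\det G}=\det(1+\Gamma Y(w)),\qquad Y(w):=Z(w)N_0G^{-1}.\tag{6.1}$$

*Step 1: the inverse Gaussian matrix.* Let $\tau_1\ge\dots\ge\tau_s$ be the squared singular values of $s^{-1/2}G^{-1}$. Its left singular vectors $u_1,\dots,u_s$ may be taken to be a Haar distributed basis independent of $\tau$.

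Delete $J\ge2$ rows from $G$ and call the result $G_J$. By interlacing,
$$\sum_{j>J}\tau_j\le s^{-1}\operatorname{Tr}(G_JG_J^*)^{-1}.$$
The trace is the sum of the inverse squared distances of the rows of $G_J$ from the spans of the other rows. Each distance is the norm of a standard Gaussian vector of dimension $J+1$. Thus
$$\mathbb E\sum_{j>J}\tau_j\le\frac1{J-1}.\tag{6.2}$$
By Edelman [7], $s$ times the squared least singular value of $G$ converges in distribution to a strictly positive variable. So $\tau_1$ is tight, and by (6.2) so is $\sum_j\tau_j$.

Let $V:\mathbb C^s\to K(0)^\perp$ be an isometry, real if $\beta=1$, which may depend on $G$ and its singular vectors. Put
$$Y_*(w):=s^{-1/2}wVG^{-1}.$$
Then $G':=\Gamma V$ is standard Gaussian and independent of $G$, so $\det(1+\Gamma Y_*(w))$ is a copy of $\Phi_s(w)$.

The squared singular values of $Y_*(w)$ are $|w|^2\tau_j$. Hence, for $M$ and $J$ large enough, $Y_*(w)$ satisfies the hypotheses of Lemma 6.1 for all $|w|\le2\rho$, with probability as close to one as we wish, uniformly in $s$. Integrate the first bound of that lemma over $|w|=2\rho$. Cauchy's formula and Montel's theorem then show that $(\Phi_s)$ is tight in $\mathcal A$.

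*Step 2: the choice of $V$.* We show that $V$ can be chosen so that
$$\sup_{|w|\le2\rho}\|Y(w)-Y_*(w)\|_{\rm HS}\to0\quad\text{in probability as }\varepsilon\to0,\tag{6.3}$$
uniformly in $n$, $s$ and the flat family.

For every $l$,
$$\mathbb E\big[\|Z_lN_0G^{-1}\|_{\rm HS}^2\mid\tau\big]=\|Z_l\|_{\rm HS}^2\sum_j\tau_j.$$
By (1.3), the terms with $l\ge2$ therefore contribute at most $\varepsilon(\sum_j\tau_j)^{1/2}$ to the conditional mean of the supremum in (6.3).

For the linear term put $v_j=\sqrt s\,Z_1N_0u_j$. Then
$$\|(Z_1N_0-s^{-1/2}V)G^{-1}\|_{\rm HS}^2=\sum_j\tau_j\|v_j-Vu_j\|^2.\tag{6.4}$$
Let $H=(Z_1N_0)^*Z_1N_0$. By (1.3), $\operatorname{Tr}H=1+O(\varepsilon)$ and $\operatorname{Tr}H^2\le4\varepsilon^2$. The fourth moments of a Haar basis give
$$\mathbb E|v_i^*v_j-\delta_{ij}\operatorname{Tr}H|^2\le C\operatorname{Tr}H^2\le C\varepsilon^2.$$
Thus, for fixed $J_1$, the vectors $v_j$ with $j\le J_1\wedge s$ become orthonormal in probability as $\varepsilon\to0$. When they are linearly independent, let the corresponding $Vu_j$ be their Gram–Schmidt orthonormalization. Complete $V$ to an isometry in any measurable way, which is possible because $n\ge2s$.

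The first $J_1$ terms of (6.4) then tend to zero in probability. For the others we use $\mathbb E[\|v_j-Vu_j\|^2\mid\tau]\le2\operatorname{Tr}H+2\le10$. By (6.2) their sum has mean at most $10/(J_1-1)$. Choosing first $J_1$ large and then $\varepsilon$ small proves (6.3).

*Step 3: conclusion.* Apply the second bound of Lemma 6.1 conditionally on $G$ and $V$, and integrate over $|w|=2\rho$. By (6.3) and Cauchy's formula, the function (6.1) and the coupled copy of $\Phi_s$ are close in probability in $\mathcal A$, uniformly in the dimensions, when $\varepsilon$ is small. The functions $\Phi_s$ form a tight family in the closed set $\{\Psi:\Psi(0)=1\}$, and the bounded functional $\Lambda$ is continuous at every point of this set. The lemma follows. ∎

## 7. Further comments

- (Comment on the moment assumption.) The condition $q>2$ makes the errors in (4.7) summable and permits the use of Morrey's inequality in Lemma 4.3. Our argument does not cover identically distributed entries that have only a finite variance.

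- (Comment on deterministic terms.) We have assumed that $F$ is centered, so monic polynomials are not included. A deterministic term adds contributions to (4.5) that depend on individual matrix elements of $\Pi_m$ and $S_m$, and these would require separate estimates.

- (Comment on the mode of convergence.) Theorem 1.4 gives convergence in distribution. Convergence of the moments of local eigenvalue counts, such as the expected number of real eigenvalues, would also require uniform integrability, which we do not prove here.

## References

[1] B. von Bahr, C.-G. Esseen, Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. *Ann. Math. Statist.* 36 (1965).

[2] G. Barbarino, V. Noferini, The limit empirical spectral distribution of complex matrix polynomials. *Random Matrices Theory Appl.* 11 (2022).

[3] C. Bordenave, On the spectrum of sum and product of non-Hermitian random matrices. *Electron. Commun. Probab.* 16 (2011).

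[4] C. Bordenave, D. Chafaï, D. García-Zelada, Convergence of the spectral radius of a random matrix through its characteristic polynomial. *Probab. Theory Related Fields* 182 (2022).

[5] D. Chafaï, D. García-Zelada, Y. Xu, On the spectral radius of the ratio of Girko matrices. Preprint (2025).

[6] S. Dubova, K. Yang, Bulk universality for complex eigenvalues of real non-symmetric random matrices with i.i.d. entries. Preprint (2024).

[7] A. Edelman, Eigenvalues and condition numbers of random matrices. *SIAM J. Matrix Anal. Appl.* 9 (1988).

[8] A. Edelman, E. Kostlan, M. Shub, How many eigenvalues of a random matrix are real? *J. Amer. Math. Soc.* 7 (1994).

[9] P. J. Forrester, A. Mays, Pfaffian point process for the Gaussian real generalised eigenvalue problem. *Probab. Theory Related Fields* 154 (2012).

[10] J. B. Hough, M. Krishnapur, Y. Peres, B. Virág, *Zeros of Gaussian Analytic Functions and Determinantal Point Processes*. AMS, 2009.

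[11] M. Krishnapur, From random matrices to random analytic functions. *Ann. Probab.* 37 (2009).

[12] A. Maltsev, M. Osman, Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries. Preprint (2023).

[13] H. Nguyen, V. Vu, Random matrices: law of the determinant. *Ann. Probab.* 42 (2014).

[14] H. Nguyen, V. Vu, Normal vector of a random hyperplane. *Int. Math. Res. Not.* (2018).

[15] M. Osman, Bulk universality for real matrices with independent and identically distributed entries. Preprint (2024).

[16] M. Rudelson, R. Vershynin, Delocalization of eigenvectors of random matrices with independent entries. *Duke Math. J.* 164 (2015).

[17] M. Talagrand, Concentration of measure and isoperimetric inequalities in product spaces. *Publ. Math. IHÉS* 81 (1995).

[18] T. Tao, V. Vu, Random matrices: the distribution of the smallest singular values. *Geom. Funct. Anal.* 20 (2010).

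[19] T. Tao, V. Vu, Random matrices: universality of ESDs and the circular law. *Ann. Probab.* 38 (2010).

[20] T. Tao, V. Vu, Random matrices: universality of local spectral statistics of non-Hermitian matrices. *Ann. Probab.* 43 (2015).
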